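\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Mb}{\overline{\mathcal{M}}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\fF}{\mathfrak{F}}
\newcommand{\fN}{\mathfrak{N}}
\newcommand{\fY}{\mathfrak{Y}}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\St}{\mathrm{St}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Exp}{Exp}
\DeclareMathOperator{\Log}{Log}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Fl}{Fl}
\DeclareMathOperator{\Gr}{Gr}
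\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\rk}{rk}

\newtheorem{thr}{Theorem}[section]
\newtheorem{prp}[thr]{Proposition}
\newtheorem{lmm}[thr]{Lemma}
\newtheorem{crl}[thr]{Corollary}
\theoremstyle{definition}
\newtheorem{rmr}[thr]{Remark}
\newtheorem{exm}[thr]{Example}

\begin{document}

\title[Betti numbers of moduli of stable twisted Higgs bundles]
{Betti numbers of moduli spaces of stable twisted Higgs bundles over curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $L$ be a line bundle of degree greater than $2g-2$ on a complex curve of genus $g\ge2$. We determine all Betti numbers and mixed Hodge numbers of the moduli space of stable $L$-twisted Higgs bundles of any rank and degree, coprime or not. To do this, we prove that the cohomological Hall algebra of semistable twisted Higgs bundles is free supercommutative, and that the pure part of the cohomology ring of the stable locus does not depend on the degree.
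\end{abstract}
\maketitle

\section{Introduction}

Fix a smooth projective complex curve $X$ of genus $g\ge2$. For coprime rank and degree, the Betti numbers of the standard moduli spaces attached to $X$ are known. Vector bundles were treated by Harder, Narasimhan, Desale and Ramanan \cite{HN,DR} and by Atiyah and Bott \cite{AB}. Higgs bundles were treated by Schiffmann \cite{Sch} and Mellit \cite{Mel}. Higgs bundles twisted by a line bundle of degree greater than $2g-2$, also called meromorphic Higgs bundles, were treated by Mozgovoy and Schiffmann \cite{MSc} and by Mozgovoy and O'Gorman \cite{MO}. In all these cases the cohomology is pure, so that it can be found by counting points.

Without the coprimality assumption the moduli space of stable objects is still smooth, but its cohomology is mixed. Two substitutes for its Betti numbers have been studied. Mozgovoy \cite{Moz} found the virtual Poincar\'e polynomial of the space of stable bundles. The intersection cohomology of the space of semistable objects was found by Mozgovoy and Reineke \cite{MR} and Meinhardt \cite{Mei}, and Maulik and Shen \cite{MSh} proved that for twisted Higgs bundles it is independent of the degree. These results do not give the Betti numbers of the stable locus, because classes of equal weight in adjacent degrees cancel in a virtual count. To our knowledge, the literature on ordinary cohomology covers only rank two \cite{CLM,DWW} and a range of low degrees \cite{AS,Dh}.

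We solve this problem for twisted Higgs bundles of all ranks and degrees. Let $L$ be a line bundle of degree $\ell>2g-2$ and let $\M(n,d)$ be the moduli space of stable pairs $(E,\varphi:E\to E\otimes L)$ of rank $n$ and degree $d$. We record the mixed Hodge numbers of a variety $Y$ in the polynomial
$$E(Y)=\sum_{i,a,b}(-1)^ih^{a,b}\big(H^i_c(Y)\big)\,u^av^bt^{i-a-b}.$$
No cancellation occurs in this sum, and the substitution $u=v=t=-z$ turns it into $\sum_i\dim H^i_c(Y)z^i$. Our main result (Theorem \ref{thr:main}) says that, for any slope $\mu$,
$$\sum_{d/n=\mu}E(\M(n,d))x^n=\frac{1-uv}{t}\Log\Big(\T\Exp\Big(\frac t{1-uv}\,\T^{-1}\sum_{d/n=\mu}E(\M(n,1))x^n\Big)\Big),$$
where $\T$ multiplies $x^n$ by $(-\sqrt{uv})^{\ell n^2}$. The polynomials $E(\M(n,1))$ are given explicitly in \cite{MO}, so this is a closed formula. It shows, in particular, that the Betti numbers of $\M(n,d)$ depend on $d$ only through $\gcd(n,d)$.

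We also prove that the pure part of $H^*(\M(n,d))$ is generated by tautological classes and is isomorphic to $H^*(\M(n,1))$ as a ring. It is moreover isomorphic to the intersection cohomology of the semistable moduli space, which gives a multiplicative form of the theorem of Maulik and Shen. For untwisted Higgs bundles, related results on independence of the degree are proved in \cite{dCMSZ} in the coprime case and in \cite{DHKSV} for BPS cohomology.

The proof has three steps. The count in \cite{Moz} rests on Reineke's formula \cite{Re} for the inverse of the sum of all semistable objects in the Hall algebra. First we carry out this inversion in cohomology, where it becomes the bar construction of the cohomological Hall algebra $\HH$ of Kontsevich and Soibelman \cite{KS}. The tools are a version of the Solomon--Tits theorem (compare \cite{Qu}) and an argument with associated primes that goes back to Duflot \cite{Du}. This reduces the problem to the computation of $\Tor^\HH(\Q,\Q)$.

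Next we show that every tautological relation on $\M(n,d)$ also holds on $\M(n,1)$. For this we restrict to Higgs fields with generic residues, where Hecke modifications change the degree. Deformation to generic parameters is used similarly in \cite{CBV,HLRV}, and Hecke modifications at a parabolic point in \cite{HMMS}.

Finally, the resulting lower bound for the number of generators of $\HH$ turns out to match the size of $\HH$ known from \cite{MO}. This forces $\HH$ to be free supercommutative. For symmetric quivers, freeness is a theorem of Efimov \cite{Ef}, and the generators were related to the stable locus by Franzen and Reineke \cite{FR}. There commutativity is immediate from the shuffle formula. For curves it is not, and general theorems of Poincar\'e--Birkhoff--Witt type \cite{DM} give it only for an associated graded algebra, which does not determine $\Tor^\HH(\Q,\Q)$.

We do not obtain the Betti numbers for vector bundles without a Higgs field, or for $L=K_X$. For vector bundles the analogue of our description is false.

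Section \ref{sec:prelim} fixes the notation and states the results that we quote. In Section \ref{sec:filt} we relate the stable loci to the bar complex of $\HH$. In Section \ref{sec:taut} we compare tautological relations in different degrees. Section \ref{sec:hall} determines $\HH$, and Section \ref{sec:betti} deduces the Betti numbers. Section \ref{sec:bundles} explains what breaks down for vector bundles.

\section{Preliminaries}\label{sec:prelim}

\subsection{Mixed Hodge series}
Cohomology has rational coefficients. Our stacks are quotients $[R/G]$ of quasi-projective varieties by linear groups. In any bounded range of degrees their cohomology is computed by the varieties $(R\times U)/G$, where $U$ is a large free open subset of a representation of $G$ (with a shift and a Tate twist in the case of compact supports). It therefore carries a mixed Hodge structure. For a smooth stack of dimension $e$, the group $H^i$ has weights $\ge i$ and is dual to $H_c^{2e-i}(e)$. Its part of weight $i$ is called the pure part and is denoted by $PH^i$.

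Let $V$ be a graded mixed Hodge structure, bounded above and finite-dimensional in each degree. Define
$$E(V)=\sum_{i,a,b}(-1)^ih^{a,b}(V^i)u^av^bt^{i-a-b},$$
and write $E(Y)=E(H^*_c(Y))$ and $\LL=uv$. We use the Adams operations $\psi_k$ that raise $u^{1/2},v^{1/2},t,x$ and any further formal variables to the $k$-th power. Put $\Exp(f)=\exp(\sum_{k\ge1}\psi_k(f)/k)$ and let $\Log$ be the inverse of $\Exp$. Symmetric and exterior powers obey the Koszul sign rule. Then $E(V[-1])=-tE(V)$. If $V$ has an additional positive grading recorded by $x$, then $E(\Sym V)=\Exp E(V)$.

\subsection{Twisted Higgs bundles}
We fix a line bundle $L$ of degree $\ell>2g-2$, a slope $\mu\in\Q$ and a point $o\in X$. A Higgs bundle is a pair $(E,\varphi:E\to E\otimes L)$, usually denoted just by $E$. The semistable Higgs bundles of slope $\mu$ form an abelian category of finite length, whose simple objects are the stable ones. Subobjects and filtrations are always taken in this category. Let $\Gamma$ be the set of $\al=(n,d)\in\Z_{>0}\times\Z$ with $d/n=\mu$, and write $n_\al=n$.

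The following facts can be found in \cite{Ni,MSc}. The stack $\fM_\al$ of semistable Higgs bundles of class $\al$ equals $[R_\al/\GL(V_\al)]$, where $R_\al$ parametrizes such bundles together with an isomorphism $V_\al\simeq H^0(E(No))$, for a fixed $N\gg0$. It has a good quotient $\pi:\fM_\al\to\Mb(\al)$, whose points are the polystable objects. The Hitchin map
$$h:\Mb(\al)\to\bigoplus_{i=1}^nH^0(L^i)$$
is proper. It is equivariant for the scaling of $\varphi$, which contracts its target to the origin.

The groups $\Ext^i(E,F)$ are the hypercohomology groups of the complex $E^\vee\otimes F\to E^\vee\otimes F\otimes L$. For semistable $E,F$ of equal slope, $\Ext^2(E,F)$ is dual to $\Hom(F,E\otimes K_X\otimes L^{-1})=0$. Hence $\fM_\al$ is smooth of dimension $\ell n^2$. For two families $\E,\E'$ of Higgs bundles, the Grothendieck--Riemann--Roch theorem gives
\begin{equation}\label{eq:grr}
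\ch\big(\RHom(\E,\E')[1]\big)=\ell\cdot\ch\big(\E_o^\vee\otimes\E'_o\big),
\end{equation}
where $\E_o$ is the restriction of $\E$ to $o$.

The stable locus $\fM^s_\al$ is a $\mathbb G_m$-gerbe over the smooth variety $\M(\al)$. If $\E$ is the universal bundle, then $\det\E_o$ has nonzero weight on this gerbe. By the Leray--Hirsch theorem,
\begin{equation}\label{eq:gerbe}
H^*(\fM^s_\al)=H^*(\M(\al))[c_1(\E_o)].
\end{equation}

The next lemma is well known.

\begin{lmm}\label{lmm:pure}
The cohomology of $\fM_\al$ is pure.
\end{lmm}
\begin{proof}
By Luna's slice theorem, near a polystable $E$ the map $\pi$ is \'etale locally the quotient map of $[\Ext^1(E,E)/\Aut E]$. So the stalk of $R^j\pi_*\Q$ at $E$ is $H^j(B\Aut E)$, which is pure of weight $j$. The contracting action gives $H^*(\fM_\al)=H^*(h^{-1}(0),R\pi_*\Q)$. As $h^{-1}(0)$ is projective, $H^i(\fM_\al)$ has weights $\le i$ by \cite[\S4.5--4.6]{Sa}. Smoothness gives the opposite inequality.
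\end{proof}

\subsection{Hall algebra and tautological classes}
Let $\fF_{\al_1,\dots,\al_k}$ be the stack of filtrations $0=E_0\subset\dots\subset E_k=E$ with $E_i/E_{i-1}$ of class $\al_i\in\Gamma$. There are maps
$$\fM_{\al_1}\times\dots\times\fM_{\al_k}\xleftarrow{\ p\ }\fF_{\al_1,\dots,\al_k}\xrightarrow{\ q\ }\fM_{\al_1+\dots+\al_k}.$$
The map $q$ is projective. The map $p$ is a tower of vector bundle stacks, of relative dimension $\ell\sum_{i<j}n_{\al_i}n_{\al_j}$, and induces an isomorphism in cohomology. The cohomological Hall algebra is
$$\HH=\Q\oplus\HH_+,\qquad\HH_+=\bigoplus_{\al\in\Gamma}\HH_\al,\qquad\HH_\al=H^*(\fM_\al),$$
with the associative product $a*b=q_*p^*(a\boxtimes b)$.

For $a\in\HH_\al\otimes\C$ of cohomological degree $|a|$ and Hodge type $(i,j)$, with $n=n_\al$, put
$$\deg a=|a|-\ell n^2,\qquad\chi(a)=(-1)^{\deg a}\,\LL^{\ell n^2/2}u^{-i}v^{-j}x^n.$$
Under the Hall product, $\deg$ is additive and $\chi$ is multiplicative. We extend $\chi$ multiplicatively to tensors. For a homogeneous subquotient $V$ of $\HH^{\otimes k}$, let $\chi(V)$ be the sum of the values of $\chi$ on a homogeneous basis. Define a linear operator $\T$ by
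$$\T(x^n)=(-\LL^{1/2})^{\ell n^2}x^n.$$
By Lemma \ref{lmm:pure} and Poincar\'e duality,
\begin{equation}\label{eq:chi}
E(\fF_{\al_1,\dots,\al_k})\,x^{n_{\al_1}+\dots+n_{\al_k}}=\T\chi(\HH_{\al_1}\otimes\dots\otimes\HH_{\al_k}).
\end{equation}

Let $\omega\in H^2(X)$ be the class of a point. Let $\DD$ be the free supercommutative algebra on symbols $\ch_k(\gamma)$, linear in $\gamma\in H^*(X)$, of degree $2k+|\gamma|-2>0$. It has a natural Hodge structure. For $\al=(n,d)$, define a homomorphism for the cup product
$$\tau_\al:\DD\to H^*(\fM_\al),\qquad\ch_k(\gamma)\mapsto\int_X\gamma\cdot\big(\ch(\E)\,e^{-d\omega/n}\big)_k,$$
where the index $k$ denotes the component of degree $2k$. The elements of its image are called tautological.

\begin{lmm}\label{lmm:deform}
The algebras $\HH$ for any two line bundles of degree $\ell$ are isomorphic, compatibly with the gradings and with the maps $\tau_\al$.
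\end{lmm}
\begin{proof}
Join the two line bundles by a family over a smooth connected curve $B$, and form the relative stacks, moduli spaces and Hitchin maps. The relative stack is smooth over $B$. By Luna's theorem it is, \'etale locally over its good quotient, a product $[\Ext^1(E,E)/\Aut E]\times B$. Hence $R\pi_*\Q$ commutes with restriction to the fibres over $B$ and has no vanishing cycles over $B$. As $h$ is proper, the same holds for $K=Rh_*R\pi_*\Q$.

The complex $K$ is equivariant for the contracting action. So the cohomology of the stack over $b\in B$ equals both the stalk of $K$ at the origin of the Hitchin base over $b$ and the cohomology of $K$ on any ball around this origin. The absence of vanishing cycles now shows that these groups form a local system on $B$. Tautological classes are flat sections of it. The Hall product is a map of local systems, because $q$ is a projective morphism between stacks smooth over $B$, so that $q_*$ commutes with restriction to fibres.
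\end{proof}

\subsection{The coprime case}
Put
$$E_n=E(\M(n,1)),\qquad I_\mu=\sum_{(n,d)\in\Gamma}E_nx^n.$$
By Lemma \ref{lmm:pure} and \eqref{eq:gerbe}, $E_n$ does not involve $t$. Let $\delta=\ell-2g+2$ and define $\Omega_n(z)$ by
\begin{multline*}
\sum_{n\ge1}\Omega_n(z)x^n=(\LL-1)(1-z)\\
\times\Log\sum_\lambda x^{|\lambda|}\prod_{s\in\lambda}(-\LL^az^l)^\delta\,
\frac{(\LL^a-u^{-1}z^{l+1})^g(\LL^{a+1}-uz^l)^g}{(\LL^a-z^{l+1})(\LL^{a+1}-z^l)}.
\end{multline*}
Here $\lambda$ runs through all partitions, and $a,l$ are the arm and leg lengths of the box $s$.

\begin{thr}[Mozgovoy--O'Gorman {\cite[Theorem 1.1]{MO}}]\label{thr:MO}
Each $\Omega_n(z)$ is a polynomial in $z$, and
\begin{equation}\label{eq:En}
E_n=(-1)^{\delta n}\,\LL^{(g-1)n^2+\delta\binom{n+1}2}\,\Omega_n(1).
\end{equation}
Moreover, after the substitution $u=v$ we have
\begin{equation}\label{eq:size}
\chi(\HH)=\T^{-1}\Big(1+\sum_{\al\in\Gamma}E(\fM_\al)x^{n_\al}\Big)=\Exp\Big(\frac{\T^{-1}I_\mu}{\LL-1}\Big).
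\end{equation}
\end{thr}

\begin{rmr}
In \cite{MO} these identities are proved for numbers of points over finite fields, with Weil numbers $\al_1,\dots,\al_g$ in place of the $g$ copies of $u$. Spreading out $X$, $L$ and $R_\al$ and taking the Poincar\'e functions of \cite[Sections 4 and 6]{Moz} gives both identities at $u=v$. This is all that is needed for Betti numbers. The count of $\M(n,1)$ is symmetric in the $\al_i$ and invariant under $\al_i\mapsto\LL/\al_i$. It is therefore a universal polynomial in $\LL^{\pm1}$ and the counts of the symmetric powers of $X$, and Katz's theorem \cite[Appendix]{HRV1} gives \eqref{eq:En} for all $u,v$.
\end{rmr}

\begin{thr}[Markman]\label{thr:markman}
The map $\tau_{(n,1)}$ is surjective.
\end{thr}
\begin{proof}
By Lemma \ref{lmm:deform} we may take $L=K_X(D)$ with $D$ effective. By \cite[Theorem 3]{Ma}, the ring $H^*(\M(n,1))$ is then generated by the K\"unneth components of the Chern character of a universal bundle. The line bundle $\mathcal N=\det R\Gamma(\E)\otimes(\det\E_o)^{g-1}$ on $\fM_{(n,1)}$ has weight one and a tautological first Chern class. So $\E\otimes\mathcal N^{-1}$ descends to a universal bundle on $\M(n,1)$, whose Chern character has tautological components. Now apply \eqref{eq:gerbe}.
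\end{proof}

\section{The complex of filtrations}\label{sec:filt}

Fix $\al=(n,d)\in\Gamma$. Let $\fF^k$ be the disjoint union of the stacks $\fF_{\al_1,\dots,\al_k}$ with $\sum\al_i=\al$, and let $q_k:\fF^k\to\fM_\al$ be the projection. Deleting the $j$-th member of a filtration defines a projective map $\partial_j:\fF^k\to\fF^{k-1}$ for $0<j<k$. We obtain a semi-simplicial stack augmented over $\fF^1=\fM_\al$. Let $\St$ be the total complex of
$$Rq_{1*}\Q\to Rq_{2*}\Q\to Rq_{3*}\Q\to\cdots,$$
with the $k$-th term placed in degree $k$ and with differential $\sum(-1)^j\partial_j^*$. For a locally closed $Z\subset\Mb(\al)$, put
$$T(Z)=H^*_c(\pi^{-1}Z,\St).$$
This is the compactly supported cohomology of an augmented semi-simplicial stack with proper face maps, so it carries a mixed Hodge structure. We will compute $T(\Mb(\al))$ in two ways.

The stalk $\St_E$ is the total cochain complex of the projective varieties $\Fl^j(E)$ of filtrations of $E$ with $j$ nonzero quotients. Suppose that $E$ has length $k$. We call two composition series $F,G$ of $E$ opposite if $G_j\cap F_{k-j}=0$ for all $j$. The series opposite to $F$ form an open subset $O_F\subset\Fl^k(E)$.

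\begin{lmm}\label{lmm:ST}
The natural map $H^*_c(O_F)[-k]\to H^*(\St_E)$ is an isomorphism.
\end{lmm}
\begin{proof}
We use induction on $k$, the case $k=1$ being trivial. Let $S=F_1$. For a filtration $G$ of $E$, let $N(G)$ be its largest member that does not contain $S$. As $S$ is simple, $N(G)\cap S=0$. The condition $\rk N(G)\le c$ says that all members of rank greater than $c$ contain $S$. It is closed and is preserved by the face maps. So $\St_E$ has a filtration whose quotients are the total complexes of compactly supported cochains of the strata $\rk N(G)=c$. In these complexes the face maps that leave the stratum are omitted.

Let $c<n-\rk S$. The stratum is a union of two open and closed parts. The first consists of the filtrations in which the member after $N(G)$ has rank $c+\rk S$, and hence equals $N(G)\oplus S$. Deleting this member is an isomorphism from the first part onto the second. Filter the complex of the stratum by the number of members other than $N(G)\oplus S$. The quotients are cones of isomorphisms, so the complex is acyclic.

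There remains the open stratum $c=n-\rk S$, where $N(G)$ belongs to the variety $C$ of complements to $S$. Its intersection with $\Fl^j(E)$ is $C\times\Fl^{j-1}(E/S)$. Therefore the natural map
$$H^*_c(C)\otimes H^*(\St_{E/S})[-1]\to H^*(\St_E)$$
is an isomorphism. As $O_F=C\times O_{F/S}$, the lemma follows by induction.
\end{proof}

A pair of opposite composition series is the same as an ordered decomposition $E=S_1\oplus\dots\oplus S_k$ into simple objects, with $S_i=F_i\cap G_{k-i+1}$. In particular, $\St_E$ is acyclic unless $E$ is polystable.

Let $Z_k\subset\Mb(\al)$ be the set of objects of length $k$. The set $Z_{\ge k}=\pi(q_k(\fF^k))$ is closed, and $Z_k$ is open in it.

\begin{prp}\label{prp:stratum}
The mixed Hodge structure $T(Z_k)$ is isomorphic to the component of class $\al$ in
$$\Sym^k\Big(\bigoplus_{\be\in\Gamma}H^*_c(\fM^s_\be)[-1]\Big).$$
\end{prp}
\begin{proof}
Let $\fY$ be the disjoint union of the stacks $\fM^s_{\al_1}\times\dots\times\fM^s_{\al_k}$ with $\sum\al_i=\al$. The component in question is the anti-invariant part of $H^*_c(\fY)[-k]$ under the symmetric group $\mathfrak S_k$.

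Let $q:\fF\to\pi^{-1}Z_k$ be the restriction of $q_k$, so that $\fF$ is the stack of composition series. By proper base change, $H^*_c(\fF,q^*\St)$ is computed by the stacks $\fF\times_{\fM_\al}\fF^j$ with $j\le k$. The last of them contains $\fY$ as the open substack of opposite pairs. We get morphisms of mixed Hodge structures
\begin{equation}\label{eq:zigzag}
T(Z_k)\xrightarrow{\ q^*\ }H^*_c(\fF,q^*\St)\xleftarrow{\ \simeq\ }H^*_c(\fY)[-k],
\end{equation}
the second of which is an isomorphism by Lemma \ref{lmm:ST}. We claim that the composition, followed by the projection onto anti-invariants, is an isomorphism. All these maps come from morphisms of complexes of sheaves on $Z_k$, namely of the direct images with compact supports. So it suffices to prove the claim with $Z_k$ replaced by one point $E=\bigoplus_jS_j^{m_j}$, where the $S_j$ are simple and pairwise non-isomorphic.

Let $A=\Aut E=\prod_j\GL_{m_j}$. Let $W_A$ be its Weyl group and $e$ the dimension of its flag variety. On $\pi^{-1}(E)$ the complex $\St$ is supported at the closed point $BA$. Each $O_F$ is an affine space of dimension $e$, so $H^*(\St_E)$ is a line in degree $2e+k$.

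The components of $\Fl^k(E)$ are copies of the flag variety of $A$. They are indexed by the words $c=(c_1,\dots,c_k)$ that list the isomorphism classes of the successive quotients. The fibre of $\fY$ over $E$ consists of one copy of $B\mathbb G_m^k$ for each word. Let $\varepsilon_c\in H^{2e+k}(\St_E)$ be the image of the class of a point of $O_F$, for $F$ in the component $c$. On this component, the second map in \eqref{eq:zigzag} is integration along the affine space $O_F$ followed by multiplication by $\varepsilon_c$.

Let $s_i$ be a simple transposition and suppose that $c_i\ne c_{i+1}$. Then $\partial_i$ maps the components $c$ and $s_ic$ isomorphically onto the same component of $\Fl^{k-1}(E)$, and no other face lands there. Taking the differential of the class of a point of that component, we see that the point classes of $c$ and $s_ic$ add up to zero in $H^*(\St_E)$. Applied to the reversed words, this gives $\varepsilon_{s_ic}=-\varepsilon_c$. We may thus regard the $\varepsilon_c$ as signs.

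The dual of $q^*$ is integration along the flag variety. Hence, up to a shift, the dual of \eqref{eq:zigzag} is the map
$$\Phi:\bigoplus_c\Q[y_1,\dots,y_k]\to H^*(BA),\qquad(f_c)\mapsto\sum_c\varepsilon_c\sum_{w\in W_A}w(f_c/\Delta_c),$$
where $\Delta_c$ is the product of $y_j-y_i$ over all $i<j$ with $c_i=c_j$. We have $\Phi\circ s_i=-\Phi$. On a summand with $c_i=c_{i+1}$ this follows from $s_i\Delta_c=-\Delta_c$. On the other summands it follows from $s_i\Delta_c=\Delta_{s_ic}$ and $\varepsilon_{s_ic}=-\varepsilon_c$.

An $\mathfrak S_k$-anti-invariant family $(f_c)$ is determined by one component $f_c$, which is an arbitrary $W_A$-anti-invariant polynomial. The map $\Phi$ sends the family to $\pm k!\,f_c/\Delta_c$. This is a bijection onto the $W_A$-invariant polynomials, which proves the claim.
\end{proof}

\begin{prp}\label{prp:split}
The mixed Hodge structure $T(\Mb(\al))$ has an increasing filtration with quotients $T(Z_1),T(Z_2),\dots$.
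\end{prp}
\begin{proof}
We must show that the connecting map vanishes in the long exact sequence
$$\cdots\to T(Z_k)\to T(Z_{\ge k})\to T(Z_{\ge k+1})\to T(Z_k)[1]\to\cdots.$$
The ring $\Lambda=H^*(B\GL_n)$ acts on this sequence and on \eqref{eq:zigzag} through the Chern classes of $\E_o$. So the graded dual $T(Z_k)^\vee$ is, up to shifts, a $\Lambda$-submodule of $H^*(\fY)$.

By \eqref{eq:gerbe}, the cohomology of $\prod_i\fM^s_{\al_i}$ is $H^*(\prod_i\M(\al_i))[y_1,\dots,y_k]$, where $y_i=c_1(\E_{i,o})/n_{\al_i}$. Filter it by the degree of the coefficients. Each quotient is a finite sum of copies of $\Q[y_1,\dots,y_k]$, on which the total Chern class acts as $\prod_i(1+y_i)^{n_{\al_i}}$. This ring is a domain of dimension $k$ and is finite over $\Lambda$. It follows that $T(Z_k)^\vee$ is finitely generated and that all its associated primes have dimension $k$.

By descending induction on $k$, the module $T(Z_{\ge k+1})^\vee$ is an iterated extension of the $T(Z_j)^\vee$ with $j>k$. So all its associated primes have dimension greater than $k$, and it has no nonzero submodule of dimension at most $k$. The image of the dual connecting map $T(Z_k)^\vee\to T(Z_{\ge k+1})^\vee$ is therefore zero.
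\end{proof}

Define
$$A_\mu=\sum_{(n,d)\in\Gamma}E(\M(n,d))x^n,\qquad W=\HH_+/(\HH_+*\HH_+)=\bigoplus_{\al\in\Gamma}W_\al.$$

\begin{prp}\label{prp:tor}
We have
$$\Exp\Big(\frac{tA_\mu}{1-\LL}\Big)=\T\sum_{k\ge0}(-t)^k\chi\big(\Tor_k^\HH(\Q,\Q)\big).$$
Moreover, restriction to the stable locus induces an isomorphism $W_\al\simeq PH^*(\fM^s_\al)$.
\end{prp}
\begin{proof}
By \eqref{eq:gerbe}, $E(H^*_c(\fM^s_\al)[-1])=tE(\M(\al))/(1-\LL)$. By the last two propositions, the left hand side equals $1+\sum_\al E(T(\Mb(\al)))x^{n_\al}$.

On the other hand, there is a spectral sequence of mixed Hodge structures
$$E_1^{k,j}=H^j_c(\fF^k)\Rightarrow T^{k+j}(\Mb(\al)).$$
By Lemma \ref{lmm:pure}, the term $E_1^{k,j}$ is pure of weight $j$. So the sequence degenerates at the second page, and $E_2^{k,j}$ is the graded piece of weight $j$ of $T^{k+j}$. Poincar\'e duality identifies the dual of $H^*_c(\fF^k)$ with the component of class $\al$ in $\HH_+^{\otimes k}$. By smooth base change, the dual of $\partial_j^*$ multiplies the $j$-th and $(j+1)$-st factors. Thus the first page is dual to the reduced bar complex of $\HH$, and the formula follows from \eqref{eq:chi}.

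For $k\ge2$, the weights of $T^{j+1}(Z_k)$ are less than $j$. Hence the map $T^{j+1}(Z_1)\to T^{j+1}(\Mb(\al))$ is an isomorphism in weight $j$. In other words, the graded piece of weight $j$ of $H^j_c(\fM^s_\al)$ maps isomorphically onto the kernel of $H^j_c(\fM_\al)\to H^j_c(\fF^2)$. The second assertion is the dual statement.
\end{proof}

\begin{rmr}
At $t=1$ the right hand side is $\T(\chi(\HH)^{-1})$, whatever the product on $\HH$ may be. This is the analogue for Higgs bundles of the main formula of \cite{Moz}. For other values of $t$ we need to know the product.
\end{rmr}

\section{Tautological relations in different degrees}\label{sec:taut}

In this section we bound $W_\al$ from below. Assume first that $n\ge2$ and $L=K_X(D)$, where $D$ is a nonempty reduced divisor. Then a Higgs field has a residue at each point of $D$. Let $\mathfrak h\subset(\C^n)^D$ be the hyperplane on which the sum of all coordinates is zero. Choose $\xi=(\xi_{y,i})\in\mathfrak h$ with the following two properties.
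\begin{enumerate}
\item For each $y\in D$, the numbers $\xi_{y,1},\dots,\xi_{y,n}$ are distinct.
\item If the subsets $J_y\subset\{1,\dots,n\}$ all have the same cardinality, different from $0$ and $n$, then $\sum_y\sum_{i\in J_y}\xi_{y,i}\ne0$.
\end{enumerate}
Let $\fN_d$ be the stack of Higgs bundles of rank $n$ and degree $d$ whose residue at each $y\in D$ has the eigenvalues $\xi_{y,i}$. Such a bundle has no proper nonzero invariant subbundle $F$, as the residues of the trace of $\varphi|_F$ would not add up to zero. Hence $\fN_d\subset\fM^s_{(n,d)}$.

\begin{lmm}\label{lmm:generic}
The restriction $H^*(\fM_{(n,1)})\to H^*(\fN_1)$ is injective.
\end{lmm}
\begin{proof}
As $\fM_{(n,1)}\simeq\M\times B\mathbb G_m$, with $\M=\M(n,1)$, we may work with coarse spaces. Let $\mathcal P\to\M$ parametrize full flags in the fibres $E_y$, $y\in D$, preserved by the residues. This map is projective and surjective and $\M$ is smooth, so $H^*(\M)\to H^*(\mathcal P)$ is injective. The ordered eigenvalues of the residues define a map $\rho:\mathcal P\to\mathfrak h$. By (1), the fibre $\rho^{-1}(\xi)$ is the coarse space of $\fN_1$. It suffices to show that $H^*(\mathcal P)\to H^*(\rho^{-1}(\xi))$ is an isomorphism.

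Let $\mathfrak b$ be the sheaf of endomorphisms of the bundle $E$ that preserve the flags, and let $\mathfrak n\subset\mathfrak b$ consist of those that are nilpotent along $D$. Then $\mathfrak b^\vee=\mathfrak n(D)$. The deformations of a point of $\mathcal P$, and those with fixed eigenvalues, are governed by the complexes
$$C=[\mathfrak b\to\mathfrak b\otimes K_X(D)],\qquad C_0=[\mathfrak b\to\mathfrak n\otimes K_X(D)].$$
By Serre duality, $\mathbb H^2(C)$ and $\mathbb H^2(C_0)$ are dual to the spaces of sections commuting with $\varphi$ of $\mathfrak n$ and of $\mathfrak b$, respectively. By stability these spaces are $0$ and $\C$. So $\mathcal P$ is smooth, and the map $\mathbb H^1(C)\to(\C^n)^D$ has corank one. Thus $\rho$ is smooth.

A quasi-projective variety with a $\C^*$-action is called semiprojective if its fixed locus is proper and every orbit has a limit at $0$. Its core consists of the orbits that also have a limit at $\infty$. We use two facts about a smooth semiprojective variety $Y$, see \cite[\S1.3]{HRV2} and \cite[Appendix B]{HLRV}. Restriction to the core is an isomorphism in cohomology. So is restriction to any fibre of a smooth surjection $Y\to\C$ that is equivariant for an action of positive weight on $\C$.

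Properness of the Hitchin map implies that $\mathcal P$ and $\rho^{-1}(\C\xi)$ are semiprojective. They are smooth and have the same core, which lies in $\rho^{-1}(0)$. The smooth equivariant map $\rho^{-1}(\C\xi)\to\C\xi$ has open image containing $0$, so it is surjective. Hence $H^*(\mathcal P)\simeq H^*(\rho^{-1}(\C\xi))\simeq H^*(\rho^{-1}(\xi))$.
\end{proof}

We now allow any $L$ of degree $\ell$ and any $\al=(n,d)$. Let $\bar\tau_\al:\DD\to W_\al$ be the map induced by $\tau_\al$. By Proposition \ref{prp:tor}, its kernel is the ideal of tautological relations on $\fM^s_\al$.

\begin{prp}\label{prp:relations}
We have $\ker\bar\tau_{(n,d)}\subset\ker\tau_{(n,1)}$. Consequently, the image of $\bar\tau_{(n,d)}$ surjects onto $H^*(\fM_{(n,1)})$.
\end{prp}
\begin{proof}
For $n=1$, tensoring by a line bundle identifies the two stacks and their tautological classes. Let $n\ge2$. By Lemma \ref{lmm:deform}, we may assume that $L=K_X(D)$ as above.

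Fix $y\in D$. On a formal neighbourhood of $y$, an object of $\fN_1$ splits canonically into the eigenline bundles $E^{(1)},\dots,E^{(n)}$ of $\varphi$. For $m\in\Z^n$ with $\sum m_i=d-1$, replace each $E^{(i)}$ by $E^{(i)}(m_iy)$. This does not change the characteristic polynomial of $\varphi$, and defines an isomorphism $\theta_m:\fN_1\to\fN_d$. Let $\lambda_i\in H^2(\fN_1)$ be the first Chern class of the $i$-th eigenline in $\E_y$. Then
$$\theta_m^*\ch(\E)=\ch(\E)+\omega\sum_im_ie^{\lambda_i}.$$
As $\omega^2=0$ and $\omega\ch(\E)=\omega\sum_ie^{\lambda_i}$, we get
\begin{equation}\label{eq:hecke}
\theta_m^*\big(\ch(\E)e^{-d\omega/n}\big)=\ch(\E)e^{-\omega/n}+\omega\sum_i\Big(m_i-\frac{d-1}n\Big)e^{\lambda_i}.
\end{equation}

The right hand side makes sense for all $m$ in the affine hyperplane $\sum m_i=d-1$ of $\Q^n$. Evaluating an element $f\in\DD$ on its K\"unneth components gives a polynomial function of $m$ with values in $H^*(\fN_1)$. Suppose that $\bar\tau_{(n,d)}(f)=0$. As $\fN_d\subset\fM^s_{(n,d)}$, this function vanishes at all integral points by \eqref{eq:hecke}. These points are Zariski dense in the hyperplane, so the function is identically zero. Its value at $m_1=\dots=m_n=(d-1)/n$ is the restriction of $\tau_{(n,1)}(f)$ to $\fN_1$. By Lemma \ref{lmm:generic}, $\tau_{(n,1)}(f)=0$.

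The last assertion follows from Theorem \ref{thr:markman}.
\end{proof}

\section{Structure of the Hall algebra}\label{sec:hall}

For $\al_1,\dots,\al_k\in\Gamma$, consider the direct sum map
$$\sigma:\fM^s_{\al_1}\times\dots\times\fM^s_{\al_k}\to\fM_{\al_1+\dots+\al_k}.$$
For $J\subset\{1,\dots,k\}$, put $\al_J=\sum_{i\in J}\al_i$ and $\E_J=\bigoplus_{i\in J}\E_i$, and let $\sigma_J$ be the map to $\fM_{\al_J}$ defined by $\E_J$. For disjoint $J,J'$, put
$$e(J,J')=c_{\mathrm{top}}\big(\E_{J,o}^\vee\otimes\E_{J',o}\big)^\ell.$$
These classes satisfy
\begin{equation}\label{eq:sym}
e(J',J)=(-1)^{\ell\rk\E_J\rk\E_{J'}}\,e(J,J').
\end{equation}
They are not zero divisors. Indeed, on the quotients of the filtration used in the proof of Proposition \ref{prp:split}, they act as products of differences $y_j-y_i$.

\begin{lmm}\label{lmm:shuffle}
Let $a_r\in\HH_{\be_r}$ for $1\le r\le m$, where $\be_r\in\Gamma$ and $\sum\be_r=\sum\al_i$. Then
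$$\sigma^*(a_1*\dots*a_m)=\sum\sigma_{J_1}^*a_1\cdots\sigma_{J_m}^*a_m\prod_{r<s}e(J_r,J_s).$$
The sum runs over the decompositions $\{1,\dots,k\}=J_1\sqcup\dots\sqcup J_m$ with $\al_{J_r}=\be_r$. In particular, it is zero for $m>k$.
\end{lmm}
\begin{proof}
By induction it suffices to treat $m=2$. Let $\al=\sum\al_i$ and write $V_\al=\bigoplus V_{\al_i}$, using the same $N$ for all classes. Put $G=\prod\GL(V_{\al_i})$ and let $\mathbb G_m^k$ be its centre. The product $Y=\prod R^s_{\al_i}$ of the stable loci is open in the fixed locus of $\mathbb G_m^k$ on $R_\al$, and $\sigma$ is the map $[Y/G]\to[R_\al/\GL(V_\al)]$.

The variety $R'=R_\al\times_{\fM_\al}\fF_{\be_1,\be_2}$ is smooth, and projective over $R_\al$. If the $S_i$ are simple, a subobject of $\bigoplus S_i$ invariant under $\mathbb G_m^k$ is a sum of some of the $S_i$. So the fixed locus of $R'$ over $Y$ consists of one copy of $Y$ for each decomposition $(J_1,J_2)$.

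We apply the localization formula in $G$-equivariant cohomology, inverting the nonzero polynomials in the classes $c_1(V_{\al_i})$. It expresses $\sigma^*q_*p^*(a_1\boxtimes a_2)$ as the sum of the classes $\sigma^*_{J_1}a_1\cdot\sigma^*_{J_2}a_2$, each multiplied by the Euler class of the virtual bundle
$$q^*T_{R_\al}-T_{R'}=\RHom(\E_{J_1},\E_{J_2})[1].$$
All weights of this virtual bundle are nonzero, and its Euler class is determined by the Chern characters of its weight components. By \eqref{eq:grr} it equals $e(J_1,J_2)$. Finally, $H^*_G(Y)$ embeds into its localization, because it is free over the polynomials in the $c_1(V_{\al_i})$, for the same reason as in \eqref{eq:gerbe}.
\end{proof}

For $a\in\HH_\al$ and $b\in\HH_\be$, put
$$a\star b=(-1)^{\ell|a|n_\be}\,a*b.$$
The sign is a bicharacter, so $\star$ is associative. The bar complexes of $\star$ and $*$ are isomorphic, by a change of signs on homogeneous tensors.

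\begin{thr}\label{thr:free}
\leavevmode
\begin{enumerate}
\item The algebra $(\HH,\star)$, graded by $\deg$, is free supercommutative on any homogeneous lift of $W$.
\item For any $\al=(n,d)\in\Gamma$, the map $\bar\tau_\al:\DD\to W_\al$ is surjective and has the same kernel as $\tau_{(n,1)}$.
\end{enumerate}
\end{thr}
\begin{proof}
Choose a totally ordered homogeneous basis of $W$ and lift it to $\HH$. Call a product $a_1*\dots*a_k$ of lifted basis elements standard if $a_1\le\dots\le a_k$ and no element with odd $\deg$ is repeated. Standard products are indexed by a basis of $\Sym W$.

We claim that a nontrivial linear combination of standard products has nonzero pullback under some $\sigma$. Among the products that occur in it, choose $a_1*\dots*a_k$ with $k$ minimal. Let $\al_i$ be the class of $a_i$ and take $\sigma$ for $\al_1,\dots,\al_k$. By Lemma \ref{lmm:shuffle}, products with more than $k$ factors pull back to zero. By the same lemma and \eqref{eq:sym}, a product with $k$ factors pulls back to $\prod_{i<j}e(\{i\},\{j\})$ times a signed sum of tensors obtained by permuting its factors. These tensors lie in
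$$W_{\al_1}\otimes\dots\otimes W_{\al_k}\subset H^*(\fM^s_{\al_1}\times\dots\times\fM^s_{\al_k}),$$
where the inclusion is given by Proposition \ref{prp:tor}.

The basis tensor $a_1\otimes\dots\otimes a_k$ arises only from the chosen product. Interchanging two adjacent equal factors $a$ of rank $n$ contributes the sign $(-1)^{|a|+\ell n^2}=(-1)^{\deg a}=1$. So the coefficient of this tensor is the product of the factorials of the multiplicities, and is nonzero. As the classes $e(J,J')$ are not zero divisors, the claim follows.

Let $W'=\bigoplus_{(n,d)\in\Gamma}H^*(\fM_{(n,1)})$, graded by rank and by $\deg$. By \eqref{eq:gerbe} and \eqref{eq:chi},
\begin{equation}\label{eq:chiW}
\chi(W')=\frac{\T^{-1}I_\mu}{\LL-1}.
\end{equation}
At $u=v$ we have $\chi(a)=(-v)^{-\deg a}x^n$. So \eqref{eq:size} says that $\HH$ and $\Sym W'$ have the same dimension in each rank and degree. By Proposition \ref{prp:relations}, $W'$ is a subquotient of $W$. Together with the claim, this gives in each rank and degree
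$$\dim\HH=\dim\Sym W'\le\dim\Sym W\le\dim\HH.$$
Both inequalities are thus equalities. The first equality shows that $W$ and $W'$ have equal dimensions in each rank and degree, so (2) follows from Proposition \ref{prp:relations}.

The second equality shows that the standard products form a basis of $\HH$. By the claim, an element of $\HH_+$ is then determined by its pullbacks under all maps $\sigma$. By Lemma \ref{lmm:shuffle} and \eqref{eq:sym}, the elements $a*b$ and $(-1)^{|a||b|+\ell n_\al n_\be}\,b*a$ have the same pullbacks, so they are equal. Equivalently, $a\star b=(-1)^{\deg a\deg b}\,b\star a$. This proves (1).
\end{proof}

\begin{crl}\label{crl:ring}
For all $n$ and $d$, there is an isomorphism of graded rings and of Hodge structures
$$PH^*(\M(n,d))\simeq H^*(\M(n,1))$$
that matches the tautological generators.
\end{crl}
\begin{proof}
By the theorem and Proposition \ref{prp:tor}, the rings $PH^*(\fM^s_{(n,d)})$ and $H^*(\fM_{(n,1)})$ are the same quotient of $\DD$. Factor out the ideal generated by $\ch_1(\omega)$, which maps to $c_1(\E_o)$, and use \eqref{eq:gerbe}.
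\end{proof}

\begin{crl}\label{crl:IH}
The restriction $IH^*(\Mb(n,d))\to H^*(\M(n,d))$ is injective, with image $PH^*(\M(n,d))$. Thus $IH^*(\Mb(n,d))$ has a canonical ring structure, and this ring does not depend on $d$.
\end{crl}
\begin{proof}
The intersection complex is pure, so its cohomology in degree $i+1$ with supports in the strictly semistable locus has weights $\ge i+1$. Hence the image of the restriction contains $PH^i(\M(n,d))$. By \cite[Theorem 0.2]{MSh}, the dimension of $IH^i(\Mb(n,d))$ is independent of $d$. By Corollary \ref{crl:ring} it equals the dimension of $PH^i(\M(n,d))$.
\end{proof}

\section{Betti numbers of the stable locus}\label{sec:betti}

Recall that $\deg L=\ell>2g-2$, that $\T(x^n)=(-\LL^{1/2})^{\ell n^2}x^n$, and that the polynomials $E_n$ are given by \eqref{eq:En}.

\begin{thr}\label{thr:main}
For any $\mu\in\Q$, we have
$$\sum_{d/n=\mu}E(\M(n,d))x^n=\frac{1-\LL}t\Log\Big(\T\Exp\Big(\frac t{1-\LL}\,\T^{-1}\sum_{d/n=\mu}E_nx^n\Big)\Big).$$
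\end{thr}
\begin{proof}
By Theorem \ref{thr:free}(1) and the Koszul resolution, the projection $\HH_+^{\otimes k}\to W^{\otimes k}$ identifies $\Tor_k^\HH(\Q,\Q)$, computed for $\star$, with the exterior power $\bigwedge^kW$ with respect to $\deg$. This projection preserves Hodge types. Therefore
$$\sum_{k\ge0}(-t)^k\chi\big(\Tor^\HH_k(\Q,\Q)\big)=\Exp(-t\chi(W)).$$
By Theorem \ref{thr:free}(2), $W$ and $W'$ are isomorphic as Hodge structures, so $\chi(W)$ is given by \eqref{eq:chiW}. Proposition \ref{prp:tor} now reads
$$\Exp\Big(\frac{tA_\mu}{1-\LL}\Big)=\T\Exp\Big(\frac{t\,\T^{-1}I_\mu}{1-\LL}\Big),$$
and it remains to apply $\Log$.
\end{proof}

\begin{crl}
The Betti numbers of $\M(n,d)$ are given by
$$\sum_i\dim H^i(\M(n,d))z^i=z^{2\ell n^2+2}\,E(\M(n,d))\big|_{u=v=t=-1/z}.$$
They depend only on $g$, $\ell$, $n$ and $r=\gcd(n,d)$, and so do the mixed Hodge numbers. The weights of $H^i(\M(n,d))$ lie between $i$ and $i+r-1$.
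\end{crl}
\begin{proof}
The formula is Poincar\'e duality on a smooth variety of dimension $\ell n^2+1$. The right hand side in Theorem \ref{thr:main} depends on $\mu$ only through its denominator $n/r$. Its coefficient of $x^n$ has degree at most $r-1$ in $t$.
\end{proof}

\begin{exm}
Let $\gcd(n,d)=2$ and $m=\ell n^2/4$. Then the theorem gives
$$E(\M(n,d))=E_n-t\sum_{i=0}^{m-1}\LL^i\,\frac{E_{n/2}^2+(-1)^i\psi_2(E_{n/2})}2.$$
For $g=2$ and $\ell=3$, the Poincar\'e polynomial of $\M(2,1)$ is
$$(1+z)^4(1+z^2+4z^3+2z^4+4z^5+8z^6+4z^7+2z^8),$$
and we find that the Poincar\'e polynomial of $\M(2,0)$ is
\begin{multline*}
(1+z)^4(1+z^2+4z^3+2z^4+5z^5+8z^6+10z^7\\
+6z^8+2z^9+4z^{10}+6z^{11}+z^{13}).
\end{multline*}
Here both $H^5$ and $H^6$ contain classes of weight $6$. So cancellation in the virtual Poincar\'e polynomial occurs already in rank two.
\end{exm}

\section{On the moduli spaces of vector bundles}\label{sec:bundles}

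The arguments of Section \ref{sec:filt} apply to semistable vector bundles of a fixed slope, with $\ell$ replaced by $g-1$. The other two steps do not. There is no residue that could be made generic. Formula \eqref{eq:grr} also fails, since the Chern character of $\RHom(\E,\E')$ involves the theta class already for line bundles. The symmetry \eqref{eq:sym} is lost with it.

The conclusion changes too. In genus two, the moduli space of semistable vector bundles of rank two and degree zero is a $\mathbb P^3$-bundle over the Jacobian, and the strictly semistable bundles form a divisor in it \cite{NR}. The class of this divisor is nonzero, but it vanishes on the stable locus. So the analogue of Corollary \ref{crl:IH} is false.

For $L=K_X$, formula \eqref{eq:grr} still holds, but the stacks $\fM_\al$ are singular and our argument does not apply. In these two cases we leave open the determination of the Betti numbers of the stable locus in arbitrary rank.

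\end{document}
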